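# The query complexity of min-max optimization is $(d/\varepsilon)^{\Theta(d)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernasconi, Castiglioni, Celli and Hollender proved that finding an $\varepsilon$-stationary point of a smooth min-max problem on $[0,1]^d\times[0,1]^d$ requires $2^{d^{\Omega(1)}}$ queries when $\varepsilon=1/\mathrm{poly}(d)$. We prove a lower bound of $(d/\varepsilon)^{\Omega(d)}$ for every $d\ge 8$ and every $\varepsilon$ below an absolute constant. It holds for randomized and quantum algorithms, and it matches grid search up to the constant in the exponent. We also settle the constant-accuracy question for the weaker, coordinatewise notion of stationarity, and prove PPAD-hardness in fixed dimension.

## 1. Introduction

Let $X,Y\subset\mathbb R^d$ be compact convex sets. Write $|\cdot|$ for the Euclidean norm and $\mathbb B(R)$ for the closed ball of radius $R$ about the origin. Call $f:X\times Y\to\mathbb R$ *normalized* if $|f|\le1$, $|\nabla f|\le 1$ and $\nabla f$ is $1$-Lipschitz. A point $(x,y)\in X\times Y$ is *$\varepsilon$-stationary* if

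$$\langle\nabla_xf(x,y),x-x'\rangle\le\varepsilon,\qquad \langle\nabla_yf(x,y),y'-y\rangle\le\varepsilon\qquad\text{for all }x'\in X,\ y'\in Y.\tag{1}$$

On the cube, the point is *coordinatewise $\varepsilon$-stationary* if (1) holds whenever $x'$ and $y'$ each differ from $x$ and $y$ in one coordinate. Both notions appear in [4], in its introduction and its Problem 1 respectively. They differ by at most a factor $d$ in $\varepsilon$. This is immaterial in [4], but it matters when $\varepsilon$ is constant.

A query returns $f$ and $\nabla f$ at a point. Algorithms must succeed with probability at least $2/3$. A quantum algorithm may query in superposition over a finite set of points, with answers rounded to any finite precision by a fixed rule.

### Previous results

Daskalakis, Skoulakis and Zampetakis [6] proved PPAD-hardness and an exponential query lower bound when the constraints couple $x$ and $y$. For product constraints, Bernasconi and Castiglioni [3] proved PPAD-hardness, later extended to quadratic objectives [2, 5]. These reductions need growing dimension. For $d=1$, Kalavasis, Patsilinakos, Skoulakis and Zampetakis [8] proved CLS-hardness and a deterministic query lower bound polynomial in $1/\varepsilon$.

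To our knowledge, the best query lower bound for product constraints in high dimension is that of Bernasconi, Castiglioni, Celli and Hollender [4]: $2^{d^{\Omega(1)}}$ queries for normalized functions on the cube, at accuracy $\varepsilon=1/\mathrm{poly}(d)$. Their parameters give $2^{\Omega(d^{1/36})}$, or $2^{\tilde\Omega(d^{1/24})}$ using their remark on sorting networks. They ask whether $\mathrm{poly}(d)$ queries suffice for every fixed $\varepsilon$.

### New results

There are absolute constants $\alpha,\varepsilon_0>0$ such that Theorems 1 and 2 hold for all $d\ge8$ and $0<\varepsilon\le\varepsilon_0$. The lower bounds apply to randomized and quantum algorithms. They hold for $C^\infty$ functions, even if a query also returns higher derivatives.

**Theorem 1.** *Finding an $\varepsilon$-stationary point of a normalized function requires*

* *(a) at least $(d/\varepsilon)^{\alpha d}$ queries if $X=Y=[0,1]^d$;*
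* *(b) at least $(1/\varepsilon)^{\alpha d}$ queries for any $X,Y$ with $\mathbb B(1/2)\subseteq X,Y\subseteq\mathbb B(1)$.*

*Both bounds are optimal up to the value of $\alpha$.*

For a fixed small $\varepsilon$, the complexity on the cube is therefore $2^{\Theta(d\log d)}$. So for definition (1), the answer to the question of [4] is no. For the coordinatewise notion, the answer depends on the normalization.

**Theorem 2.** *Consider finding a coordinatewise $\varepsilon$-stationary point on $[0,1]^d\times[0,1]^d$.*

* *(a) For normalized functions this requires $(1/\varepsilon)^{\alpha\min\{d,1/\varepsilon\}}$ queries. For $\varepsilon\le1/d$ this is optimal up to $\alpha$.*
* *(b) If $\nabla f$ is $1$-Lipschitz, $|\nabla f|\le\sqrt d$ and $|f|\le d$, it requires $(1/\varepsilon)^{\alpha d}$ queries.*
* *(c) For normalized functions, $\exp(O(\varepsilon^{-4}\log^2(1/\varepsilon)))$ randomized queries suffice, independently of $d$.*

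**Theorem 3.** *Let a normalized $f$ on $[0,1]^8\times[0,1]^8$ be given by a polynomial-time Turing machine that approximates $f$ and $\nabla f$ to any requested precision. Let $\varepsilon$ be given in binary. Finding an $\varepsilon$-stationary point is PPAD-hard.*

### Method

The proof has three steps.

1. We encode End-of-Line in a vector field that is a gradient except for one term, a multiple of $\nabla\theta$ for a fixed angular coordinate $\theta$. This adapts the tubes of Hirsch, Papadimitriou and Vavasis [7] and Rubinstein's use of codes in the Euclidean norm [11].
2. We build an endless staircase. This is a function $W(\tau,w)$, periodic in $\tau$, with $\partial_\tau W>0$ at every critical point of $W(\tau,\cdot)$ that does not reveal a solution. It uses a gadget $\langle p,V(q)\rangle+M|p|^2$. The gadget, and the idea of combining an inner and an outer hard instance, come from [3, 4].
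3. We substitute $\tau=\pm\omega\theta$ with $\omega$ large, in the spirit of Nash's corrugations [10]. The staircase then supplies the non-gradient term.

The construction in [4] needs polynomially many copies of the inner instance for each gate of a circuit. Ours needs one copy in total, and its estimates do not depend on the dimension.

## 2. Preliminaries

### End-of-Line

An *instance* $\Gamma$ is a directed graph on $\{0,\dots,N\}$, with loops allowed, in which all in-degrees and out-degrees are at most one. Vertex $0$ has a successor and no predecessor. Write $S(v)$ and $P(v)$ for the successor and predecessor of $v$, or $\bot$ if absent. An *end* is a vertex $v\ne0$ with $S(v)=\bot$ or $P(v)=\bot$. To *probe* $v$ is to read $S(v)$ and $P(v)$.

**Lemma 4.** *For $N\ge2$, finding an end requires $\Omega(\sqrt N)$ probes, for quantum and hence also for randomized algorithms.*

*Proof.* We use Ambainis's adversary theorem [1], in the following form. Take a relation between two disjoint sets of strings over a finite alphabet, in which every string has at least $D$ partners. Let $l_{\Gamma,i}$ count the partners of $\Gamma$ that differ from it at position $i$. Suppose $l_{\Gamma,i}\,l_{\Gamma',i}\le l$ whenever partners $\Gamma,\Gamma'$ differ at $i$. Then distinguishing the two sets requires $\Omega(D/\sqrt l)$ quantum queries.

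Our strings are the tables $(S,P)$ of the instances in which every nonzero vertex has a predecessor. Such an instance has a unique end $e$, and $S(e)=\bot$. Split the instances according to the parity of $e$.

For each $e'\ne0$ of the opposite parity, form a partner by replacing the edge $e'\to S(e')$ with $e\to S(e')$. Its end is $e'$. This relation is symmetric, and we may take $D=\lfloor N/2\rfloor$.

The partners differ only in the entries $S(e)$, $S(e')$ and $P(S(e'))$. Thus, in any instance, each entry other than the successor entry of its end is changed by at most one partner. Partners have different ends, so we may take $l=N$. ∎

### Dimension-free estimates

Fix an integer $n\ge1$ and a number $0<\sigma\le1/100$, and put $m=2n+2$. Fix *codewords* $c_0=0,c_1,\dots,c_N$ in the unit ball of $\mathbb R^n$, at mutual distances at least $10\sigma$.

A number is *tame* if its absolute value is at most $\sigma^{-C}$ for an absolute constant $C$. A smooth map is *tame* if, for each $j\ge0$, its $j$th derivative has operator norm at most $\sigma^{-C_j}$ everywhere, with $C_j$ depending only on $j$. These constants never depend on $n$, the codewords or $\Gamma$. All numerical parameters in the construction are chosen as functions of $\sigma$ alone.

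The chain and product rules introduce no dimension factors in operator norms. So tameness is preserved by a bounded number of sums, products, inner products, compositions and differentiations. It is also preserved by summing any number of uniformly tame functions with disjoint supports.

Let $\beta$ be the standard smooth step. It is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, and equals $e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$ in between. It satisfies $0\le\beta'\le2$.

On any Euclidean space, put $\chi(w)=\beta(2-|w|)$. Then $\chi=1$ for $|w|\le1$, $\chi=0$ for $|w|\ge2$, and $|\nabla\chi|\le2$. Like any radial function whose profile is fixed, smooth, and constant near $0$ and $\infty$, it is a smooth function of $|w|^2$ and is tame.

We use the following observation twice.

**Cutoff.** Let $Q$ be a quadratic form with $|\nabla Q(w)|=|w|$. Suppose $|h|,|\nabla h|\le B$, and let $R\ge3B+1$. Then $Q+\chi(\cdot/R)h$ equals $Q+h$ on $|w|\le R$. Its gradient has norm at least $1$ on $|w|\ge R$, because the gradient of $\chi(\cdot/R)h$ has norm at most $3B$.

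## 3. A hard vector field that is almost a gradient

Write $z=(\zeta,u)\in\mathbb R^2\times\mathbb R^{2n}=\mathbb R^m$, with $u=(u^1,u^2)$ and $u^1,u^2\in\mathbb R^n$. Call $z$ *revealing* if $|u^1-c_v|\le4\sigma$ for some end $v$. Use polar coordinates about $(-1,0)$:

$$\zeta=(\rho\cos\theta-1,\ \rho\sin\theta),\qquad\theta\in(-\pi,\pi].$$

For each vertex $v$, let $c_v^-=c_{P(v)}$ and $c_v^+=c_{S(v)}$, using $c_v$ instead when the neighbour is absent. Define the *strand*

$$b_v(\theta)=\big(c_v+\beta(-\theta-1)(c_v^--c_v),\ \ c_v+\beta(\theta-1)(c_v^+-c_v)\big).$$

Its first component is $c_v$ for $\theta\ge-1$, and its second component is $c_v$ for $\theta\le1$. Hence distinct strands are at least $10\sigma$ apart at every angle. Put

$$\nu_v(z)=(\rho-1,\ u-b_v(\theta)),\qquad r_v(z)=|\nu_v(z)|/\sigma.$$

The *tubes* $\{r_v\le4\}$ are pairwise disjoint.

Define a weight $\kappa_v(\theta)$ as follows. Start with $1$, multiply by $\beta(2+\theta/\sigma)$ if $P(v)=\bot$, and multiply by $\beta(2-\theta/\sigma)$ if $S(v)=\bot$.

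We use three fixed profiles.

* $g_0(r)=C_0(\beta(r/2-1/4)-1)$, with $C_0>0$ chosen so that $g_0'\ge1$ on $[1,2]$. It is nonpositive, nondecreasing, and zero for $r\ge5/2$.
* $g_-(r)=\beta(4-3r)$. It equals $1$ on $[0,1]$ and vanishes for $r\ge4/3$.
* $g_+(r)=\beta(3r-5)\beta(4-r)$. It equals $1$ on $[2,3]$ and vanishes outside $[5/3,4]$.

Set

$$\phi(z)=\tfrac12|z|^2+\sum_v\kappa_v(\theta)g_0(r_v),\qquad a_\pm(z)=\sum_v\kappa_v(\theta)g_\pm(r_v),$$

$$U_\lambda=\nabla\phi+\lambda(a_+^2-a_-^2)\nabla\theta.$$

All terms involving $\theta$ vanish near $\rho=0$, and are defined to be zero there.

**Lemma 5.**

1. *The functions $\phi-\frac12|z|^2$ and $a_\pm$ are smooth, tame, and supported in $\{|z|\le3,\ \rho\ge1/2\}$. The functions $a_+,a_-$ take values in $[0,1]$ and have disjoint supports.*
2. *Near any given $z$, these functions are determined by probing two vertices: those whose codewords are nearest to $u^1$ and to $u^2$.*
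3. *There is a tame $\Lambda\ge1$ such that $|U_\lambda(z)|\ge\sigma/2$ for every $\lambda\ge\Lambda$ and every non-revealing $z$.*

*Proof.* (1) In a tube we have $|\rho-1|\le4\sigma$, $|\zeta|\le2+4\sigma$ and $|u|\le\sqrt2+4\sigma$. So $|z|<3$.

For $\theta\ge2$, the summands with nonzero weight correspond to the edges $v\to v'$, indexed by their tails. For $\theta\le-2$ they correspond to the same edges, indexed by their heads. In both cases the weight is $1$ and the strand is at $(c_v,c_{v'})$. So the sums are smooth across $\theta=\pi$. The remaining claims follow from the profiles and the disjointness of the tubes.

(2) If the tube of $v$ contains a point at distance less than $\sigma$ from $z$, then $|u^1-c_v|<5\sigma$ or $|u^2-c_v|<5\sigma$. So $v$ is one of the two probed vertices.

(3) Choose a tame $\Lambda\ge2(1+\sup_{|z|\le3}|\nabla\phi|)$, and write $U=U_\lambda(z)$. Let $e_\theta$ be the unit angular vector. Then $\nabla\theta=e_\theta/\rho$ and $\langle z,e_\theta\rangle=\sin\theta$. We first note that

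$$|z|<\sigma/2\quad\Longrightarrow\quad\kappa_0(\theta)=1\ \text{ and }\ r_0<1.\tag{2}$$

Indeed, in this case $\cos\theta>0$ and $|\sin\theta|<\sigma/2$, so $|\theta|<\sigma$. Hence $\kappa_0(\theta)=1$, $b_0(\theta)=0$ and $|\nu_0|\le|z|$.

If $z$ lies in no tube, or lies in the tube of a vertex $v$ with $\kappa_v(\theta)=0$, then $U=z$ and (2) gives the claim.

Now let $z$ lie in the tube of $v$, with $\kappa_v(\theta)>0$, and put $r=r_v(z)$. The component of $U$ orthogonal to $e_\theta$, in the $(\rho,u)$ directions, is

$$U^\perp=(\rho-\cos\theta,\ u)+\frac{\kappa_v(\theta)\,g_0'(r)}{\sigma}\,\frac{\nu_v}{|\nu_v|},$$

where the last term is zero for $r\le1/2$. The first two cases handle the start of the line.

*Case 1: $v=0$, $-2\sigma\le\theta\le0$ and $r\ge1$.* Here $\nu_0=(\rho-1,u)$. Since $g_0'\ge0$,

$$|U^\perp|\ge|\nu_0|-(1-\cos\theta)\ge\sigma-2\sigma^2\ge\sigma/2.$$

*Case 2: $v=0$, $-2\sigma\le\theta\le-\sigma$ and $r\le1$.* Here $a_+=0$, $\kappa_0'\ge0$, and $r$ does not depend on $\theta$. So

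$$\langle U,e_\theta\rangle=\sin\theta+\big(\kappa_0'(\theta)g_0(r)-\lambda a_-^2\big)/\rho\le\sin\theta\le-\sigma/2.$$

In all remaining cases $\kappa_v(\theta)=1$. To see this, suppose $0<\kappa_v(\theta)<1$. If $v=0$, we are in Case 1 or 2. Otherwise $v$ is an end and $|\theta|<2\sigma$, so $z$ is revealing.

*Case 3: $r\le1$ or $2\le r\le3$.* Here $|a_+^2-a_-^2|=1$. So $|U|\ge\lambda/\rho-|\nabla\phi|\ge1$.

*Case 4: $1\le r\le2$.* Here $|U^\perp|\ge1/\sigma-|z|\ge1$.

*Case 5: $3\le r\le4$.* Here $U=z+\lambda a_+^2e_\theta/\rho$. If $v\ne0$, one of $u^1,u^2$ is within $4\sigma$ of $c_v$, so $|U|\ge|u|\ge6\sigma$. If $v=0$, then $\theta>0$ because we are not in Case 1. Then $\langle z,e_\theta\rangle\ge0$, so $|U|\ge|z|\ge\sigma/2$ by (2). ∎

## 4. An endless staircase

Write $U_\Lambda(q)=q+F(q)$ for $q\in\mathbb R^m$. The map $F$ is tame and vanishes for $|q|>3$. Put $\eta=\sigma/2$. By Lemma 5,

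$$|q+F(q)|\ge\eta\qquad\text{whenever $q$ is not revealing.}\tag{3}$$

For $w=(q,p)\in\mathbb R^m\times\mathbb R^m$, let $Q(w)=\langle q,p\rangle$. Note that $|\nabla Q(w)|=|w|$.

**Lemma 6.** *There are a number $\delta\in(0,1)$ with $1/\delta$ tame, and a tame function $H(\tau,w)$, with the following properties. The function $H$ is $2\pi$-periodic in $\tau$, vanishes when $|w|$ exceeds a tame radius, and depends on $\Gamma$ only through $F(q)$. If $q$ is not revealing, then*

$$|\nabla Q(w)+\nabla_wH(\tau,w)|\le\delta\quad\Longrightarrow\quad\partial_\tau H(\tau,w)\ge\sigma^2.$$

*Proof.* Take a tame $B\ge3$ with $|F|\le B$. Put $M_0=60B^2/\eta$ and $\delta=1/M_0$. As $\tau$ runs through $[0,2\pi]$, let $(s(\tau),M(\tau))$ travel around a rectangle in four phases of equal length:

| Phase | $s$ | $M$ |
|---|---|---|
| I | $1$ | increases from $-M_0$ to $M_0$ |
| II | decreases from $1$ to $0$ | $M_0$ |
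| III | $0$ | decreases from $M_0$ to $-M_0$ |
| IV | increases from $0$ to $1$ | $-M_0$ |

In each phase the moving variable follows a rescaled copy of $\beta$. So $s$ and $M$ extend to smooth periodic functions. Define the tame function

$$H_0(\tau,w)=s\,\chi(p)\langle p,F(q)\rangle+\tfrac12M\,\chi(p/2)|p|^2.$$

Suppose that $|\nabla_w(Q+H_0)|\le\delta$ at $(\tau,w)$, and that $q$ is not revealing.

*Step 1: bounds on $p$.* We have

$$\nabla_q(Q+H_0)=p+s\chi(p)DF(q)^{\mathsf T}p.$$

The second term vanishes if $s=0$, if $|q|>3$, or if $|p|\ge2$. Each of these conditions therefore forces $|p|\le\delta$. In particular $|p|<2$ always holds, and so

$$\nabla_p(Q+H_0)=q+s\chi(p)F(q)+s\langle p,F(q)\rangle\nabla\chi(p)+Mp.\tag{4}$$

It follows that

$$|M|\,|p|\le7B.\tag{5}$$

For $|q|\le3$, this holds because (4) gives $|M||p|\le\delta+3+B+4B$. For $|q|>3$, it holds because $|p|\le\delta=1/M_0$.

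If $s=1$ and $|p|\le1$, the right side of (4) is $q+F(q)+Mp$. Then (3) gives $|M||p|\ge\eta-\delta\ge\eta/2$. So, whether or not $|p|\le1$,

$$s=1\quad\Longrightarrow\quad|p|^2\ge\frac{\eta^2}{\eta^2+4M^2}.\tag{6}$$

*Step 2: a net gain over one period.* At our point,

$$\partial_\tau H_0=s'\chi(p)\langle p,F(q)\rangle+\tfrac12M'|p|^2.$$

Use (6) in phase I, (5) in phases II and IV, and $|p|\le\delta$ in phase III. This gives $\partial_\tau H_0\ge\ell(\tau)$, where

$$\ell=\begin{cases}\dfrac{M'}2\cdot\dfrac{\eta^2}{\eta^2+4M^2}&\text{in phase I},\\[2mm] -7B^2|s'|/M_0&\text{in phases II and IV},\\[1mm] M'\delta^2/2&\text{in phase III}.\end{cases}$$

The function $\ell$ is independent of $\Gamma$. It is smooth and tame, since $s'$ and $M'$ have constant sign in each phase and vanish to infinite order at the junctions. Moreover,

$$\int_0^{2\pi}\ell\,d\tau=\frac\eta2\arctan\frac{2M_0}{\eta}-\frac{14B^2}{M_0}-M_0\delta^2\ \ge\ \frac\eta2-\frac{15B^2}{M_0}=\frac\eta4.$$

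So the mean $\bar\ell$ of $\ell$ satisfies $\bar\ell\ge\sigma/(16\pi)\ge\sigma^2$.

*Step 3: spreading the gain.* The function

$$H_1(\tau,w)=H_0(\tau,w)+\int_0^\tau(\bar\ell-\ell(t))\,dt$$

is tame and periodic, and it has the same $w$-gradient as $H_0$. At every point considered above, $\partial_\tau H_1\ge\bar\ell\ge\sigma^2$.

Finally, let $H=\chi(w/R)H_1$, with a tame $R$ as in the cutoff observation. If $|\nabla_w(Q+H)|\le\delta<1$, then $|w|<R$, and there $H=H_1$. ∎

## 5. The hard function

Put $a=a_++a_-$, so $0\le a\le1$. Take a tame $K\ge1$ that bounds

$$|H|,\quad|\partial_\tau H|,\quad|\nabla_wH|,\quad|\langle w,\nabla_wH\rangle|,\quad|\nabla a|.$$

Define

$$A=\frac{2(3K^2+2)}\sigma,\qquad\omega=\Big\lceil\frac{A\Lambda}{\sigma^2}\Big\rceil,\qquad\mu=\min\Big\{\Big(\frac\delta{4K}\Big)^2,\ \frac1{4\omega K}\Big\}.$$

The numbers $A$, $\omega$ and $1/\mu$ are tame. With $t(z)=a(z)+\mu$, set

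$$\Phi(z,w)=A\phi(z)+Q(w)+a_+(z)^2\,H\Big(\omega\theta(z),\frac w{t(z)}\Big)+a_-(z)^2\,H\Big(-\omega\theta(z),\frac w{t(z)}\Big).$$

This function is smooth, because $\omega$ is an integer and $H$ is periodic. On the supports of the last two terms, $\rho\ge1/2$, $\mu\le t\le2$, and $|w|$ is at most a tame number. Hence $\Phi-\frac A2|z|^2-Q(w)$ is tame.

**Lemma 7.** *If $w=(q,p)$ and $|\nabla\Phi(z,w)|\le\mu\delta/2$, then $z$ or $q/t(z)$ is revealing.*

*Proof.* Suppose neither is revealing. We show that $|\nabla_z\Phi|\ge1$, which is a contradiction.

If $a(z)=0$, then $\nabla_z\Phi=AU_\Lambda(z)$, whose norm is at least $A\sigma/2\ge1$.

Otherwise, exactly one of $a_\pm$ is nonzero near $z$. Let $\varsigma\in\{+1,-1\}$ be its subscript and put $\hat w=w/t$. Evaluate $H$ and its derivatives at $(\varsigma\omega\theta,\hat w)$. Then

$$\nabla_w\Phi=t\big[\nabla Q(\hat w)+(a/t)^2\nabla_wH\big],\tag{7}$$

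$$\nabla_z\Phi=A\nabla\phi+\varsigma\omega a^2\,\partial_\tau H\,\nabla\theta+E,\tag{8}$$

where

$$E=\Big(2aH-\frac{a^2}t\langle\hat w,\nabla_wH\rangle\Big)\nabla a,\qquad |E|\le3K^2.$$

Note that $\varsigma a^2=a_+^2-a_-^2$.

*Suppose $a\ge\sqrt\mu$.* Then $1-(a/t)^2\le2\mu/t\le2\sqrt\mu$. By (7),

$$|\nabla Q(\hat w)+\nabla_wH|\le\delta/2+2\sqrt\mu\,K\le\delta.$$

Lemma 6 gives $\partial_\tau H\ge\sigma^2$. So $\lambda:=\omega\,\partial_\tau H/A\ge\Lambda$, and (8) reads $\nabla_z\Phi=AU_\lambda(z)+E$.

*Suppose $a<\sqrt\mu$.* Put $\lambda=\omega\sigma^2/A\ge\Lambda$. By (8) and $|\nabla\theta|\le2$,

$$|\nabla_z\Phi-AU_\lambda(z)-E|\le2\omega\mu(K+1)\le1.$$

In both cases Lemma 5 gives $|\nabla_z\Phi|\ge A\sigma/2-3K^2-1=1$. ∎

We now normalize $\Phi$ and divide its variables between the two players.

**Proposition 8.** *There is an absolute positive integer $C_*$ such that the following holds with $\gamma=\sigma^{C_*}$. For every $k\ge4n+4$ and every instance $\Gamma$, there is a smooth function $G:\mathbb R^k\times\mathbb R^k\to\mathbb R$ with these properties.*

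* *(G1) $|\nabla G|\le1$, $\|D^2G\|\le1$ and $|G(x,y)|\le\frac12+\gamma\max\{|x|,|y|\}$.*
* *(G2) If $|x|\ge1/4$, then $\nabla_xG$ is a positive multiple of $x$. If $|y|\ge1/4$, then $\nabla_yG$ is a negative multiple of $y$.*
* *(G3) Four adaptive probes determine $G$ in a neighbourhood of any given point.*
* *(G4) If $|\nabla G|<\gamma$ at that point, one of the four probed vertices is an end.*

*Proof.* Change variables to

$$x=\Big(\sqrt A\,z,\ \frac{q+p}{\sqrt2},\ x''\Big),\qquad y=\Big(\frac{q-p}{\sqrt2},\ y''\Big),$$

where $x''$ and $y''$ pad each vector to dimension $k$. This is possible since $k\ge2m$. Let $Q_0=\frac12|x|^2-\frac12|y|^2$. Then

$$\Phi+\tfrac12|x''|^2-\tfrac12|y''|^2=Q_0+h_0$$

with $h_0$ tame, and $|\nabla\Phi|\le\sqrt A\,|\nabla(Q_0+h_0)|$.

Apply the cutoff observation with a tame radius $R_1$, and rescale by $8R_1$. That is, for $\xi=(x,y)$ put

$$h(\xi)=(8R_1)^{-2}\chi(8\xi)\,h_0(8R_1\xi).$$

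The function $h$ is tame and vanishes for $|\xi|\ge1/4$.

Let $\gamma_1$ be a fixed power of $\sigma$ with $\gamma_1\le\mu\delta/(16R_1\sqrt A)$. Suppose $|\nabla(Q_0+h)(\xi)|<\gamma_1$. The cutoff observation gives $|8R_1\xi|<R_1$. Hence the point $(z,w)$ corresponding to $8R_1\xi$ satisfies the hypothesis of Lemma 7.

Next we flatten $Q_0$ far from the origin. For $r\ge0$ let

$$\Psi(r)=\big(1-\beta(4r-1)\big)\frac{r^2}2+\beta(4r-1)\Big(\frac18+\gamma_1r\Big).$$

Then $\Psi(r)=r^2/2$ for $r\le1/4$, and $0\le\Psi(r)\le\frac18+\gamma_1r$ for all $r$. Also $\Psi'(r)\ge\gamma_1$ for $r\ge1/4$, because $\gamma_1\le1/4$ and the term containing $\beta'$ is nonnegative. The gradient and Hessian of $x\mapsto\Psi(|x|)$ are bounded by absolute constants.

Define

$$G(x,y)=\frac{\Psi(|x|)-\Psi(|y|)+h(x,y)}L,\qquad\gamma=\frac{\gamma_1}L,$$

where $L$ is a fixed power of $1/\sigma$, large enough for (G1). Property (G2) holds because $h$ and $\nabla h$ vanish when $|x|\ge1/4$ or $|y|\ge1/4$.

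For (G3), let $(z,w)$ correspond to $8R_1\xi$. By Lemma 5, two probes determine $\phi$ and $a_\pm$ near $z$. Two more determine $F$ near $q/t(z)$.

For (G4), note that $|\nabla G|<\gamma$ forces $|x|,|y|<1/4$. There $LG=Q_0+h$, so $z$ or $q/t(z)$ is revealing by Lemma 7. The codeword nearest to the $u^1$-component of a revealing point belongs to an end, and that vertex was probed. ∎

**Corollary 9.** *There are absolute constants $\alpha_1,\gamma_0>0$ such that, for all $k\ge8$ and $0<\gamma\le\gamma_0$, the following holds. Finding a point with $|\nabla G|<\gamma$, for smooth $G$ on $\mathbb R^k\times\mathbb R^k$ satisfying (G1) and (G2), requires $\gamma^{-\alpha_1k}$ queries.*

*Proof.* Take $n=\lfloor k/4\rfloor-1\ge k/11$ and $\sigma=\gamma^{1/C_*}$. As codewords take a maximal $10\sigma$-separated subset of the unit ball that contains $0$. Balls of radius $10\sigma$ about the codewords cover the unit ball. So

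$$N+1\ge(10\sigma)^{-n}\ge\sigma^{-n/2}.$$

By (G3), a query to $G$ and its derivatives can be simulated with four probes. A quantum query needs eight: probe, write the answer, and undo the probes. By (G4), four more probes turn a correct output into an end.

By Lemma 4, an algorithm making $T$ queries therefore has $T+1=\Omega(\sigma^{-n/4})$. For small enough $\gamma_0$, this gives $T\ge\sigma^{-n/8}\ge\gamma^{-k/(88C_*)}$. ∎

## 6. Proofs of the lower bounds

We first check that the constraints create no additional solutions.

**Lemma 10.** *Let $G$ satisfy (G2), and let $X,Y\supseteq\mathbb B(R)$ with $R\ge1/2$. Every $\varepsilon$-stationary point of $G$ on $X\times Y$ has $|\nabla G|<3\varepsilon/R$.*

*Proof.* Let $g=\nabla_xG(x,y)$. Maximizing (1) over $x'\in\mathbb B(R)$ gives $\langle g,x\rangle+R|g|\le\varepsilon$. If $|x|\ge1/4$, then $\langle g,x\rangle\ge0$. Otherwise $\langle g,x\rangle\ge-|g|/4\ge-R|g|/2$. In both cases $|g|\le2\varepsilon/R$. The same argument applies to $-\nabla_yG$, and $2\sqrt2<3$. ∎

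From now on we translate the cube to $[-\frac12,\frac12]^d$.

### Proof of Theorem 1

*Part (b).* Take $k=d$, $\gamma=6\varepsilon$ and $f=G$. This function is normalized on $X\times Y$ by (G1). Apply Lemma 10 with $R=1/2$, and then Corollary 9.

*Part (a).* We use Kashin's theorem [9]: there is an absolute constant $c_{\rm K}\in(0,1/4]$ such that every $\mathbb R^d$ has a subspace of dimension $\lfloor d/2\rfloor$ on which

$$\|v\|_1\ge c_{\rm K}\sqrt d\,|v|.$$

For $d\ge16$, use this subspace. For $8\le d<16$, use all of $\mathbb R^d$, where the inequality is trivial. In both cases the dimension $k$ of the subspace satisfies $k\ge\max\{8,d/3\}$.

Let $J$ be a $k\times d$ matrix whose rows form an orthonormal basis of the subspace. The convex set $Z=J[-\frac12,\frac12]^d$ has support function $v\mapsto\frac12\|J^{\mathsf T}v\|_1$. Therefore

$$\mathbb B(R)\subseteq Z\subseteq\mathbb B(\sqrt d/2),\qquad R=\tfrac12\max\{1,\ c_{\rm K}\sqrt d\}.\tag{9}$$

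Put $\gamma=3\varepsilon/R$ and $f(x,y)=G(Jx,Jy)$. By (G1), $f$ and $\nabla f$ are $1$-Lipschitz, and $|f|\le\frac12+3\varepsilon/c_{\rm K}\le1$ for small $\varepsilon_0$. So $f$ is normalized. Each query to $f$ costs one query to $G$.

If $(x,y)$ is $\varepsilon$-stationary for $f$, then $(Jx,Jy)$ is $\varepsilon$-stationary for $G$ on $Z\times Z$. Lemma 10 gives $|\nabla G(Jx,Jy)|<\gamma$. For small $\varepsilon_0$ we have $\gamma\le\gamma_0$ and

$$\frac1\gamma\ge \frac{c_{\rm K}\sqrt d}{6\varepsilon}\ge\sqrt{d/\varepsilon}.$$

Corollary 9 now gives the lower bound $(d/\varepsilon)^{\alpha_1d/6}$.

*Optimality.* An exact stationary point exists, by Brouwer's theorem applied to projected gradient descent-ascent. If $X$ and $Y$ have diameter at most $D$, the left sides of (1) are $(D+1)$-Lipschitz in $(x,y)$. So every $\varepsilon/(D+1)$-net of $X\times Y$ contains an $\varepsilon$-stationary point, and one query tests each point of the net. There are such nets of size $(O(d/\varepsilon))^{2d}$ in case (a) and $(O(1/\varepsilon))^{2d}$ in case (b). ∎

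### Proof of Theorem 2(a) and (b)

We decrease $\alpha$ and $\varepsilon_0$ as needed.

*Part (a).* Let $\varepsilon_1$ be the accuracy threshold obtained in the proof of Theorem 1. For $\varepsilon\le\varepsilon_1/8$, put $k=\min\{d,\lfloor\varepsilon_1/\varepsilon\rfloor\}\ge8$.

Consider functions that depend only on the first $k$ coordinates of each player. A coordinatewise $\varepsilon$-stationary point of such a function is $k\varepsilon$-stationary. Theorem 1(a), in dimension $k$ and at accuracy $k\varepsilon$, gives the lower bound $(1/\varepsilon)^{\Omega(k)}$. For $\varepsilon\le1/d$, the net above has size $(1/\varepsilon)^{O(d)}$.

*Part (b).* Take $J,Z,R$ as in (9), let $\gamma=6\varepsilon/c_{\rm K}^2$, and set

$$f(x,y)=4R^2\,G\Big(\frac{Jx}{2R},\frac{Jy}{2R}\Big).$$

The set $Z'=Z/(2R)$ lies between $\mathbb B(1/2)$ and $\mathbb B(1/(2c_{\rm K}))$. Since $2R\le\sqrt d$, property (G1) gives the required bounds on $f$ for small $\varepsilon_0$.

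A coordinatewise $\varepsilon$-stationary point of $f$ is $d\varepsilon$-stationary. Its image is then stationary for $G$ on $Z'\times Z'$ with accuracy $d\varepsilon/(4R^2)\le\varepsilon/c_{\rm K}^2$. Apply Lemma 10 and Corollary 9. ∎

### Proof of Theorem 3

We reduce from the PPAD-complete problem End-of-Line. Its input is a pair of circuits $S_0,P_0$ on $\{0,\dots,2^b-1\}$ with $P_0(0)=0\ne S_0(0)$. A solution is a vertex $v$ with $P_0(S_0(v))\ne v$, or with $S_0(P_0(v))\ne v\ne0$.

Draw an edge $v\to v'$ whenever $v\ne v'$, $S_0(v)=v'$ and $P_0(v')=v$. If $0$ has no outgoing edge, it is a solution. Otherwise, add a loop at every isolated vertex. This gives an instance $\Gamma$ in which every end is a solution, and a probe takes polynomial time.

Apply Proposition 8 with $n=1$, $k=8$, $\sigma=2^{-b}/100$ and $c_v=10\sigma v$. Let $f=G$ on the centred cubes, and let $\varepsilon=\gamma/6$, a rational with $O(b)$ bits. By (G1), $f$ is normalized. By Lemma 10 and (G4), every $\varepsilon$-stationary point yields an end.

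It remains to check efficiency. Take $\Lambda$, $B$, $K$ and the cutoff radii to be fixed powers of $1/\sigma$. Given the four probes, $G$ is locally a formula of bounded size in $\beta$ and elementary functions. This includes the integral in Lemma 6, since $\ell$ has an elementary primitive in $s$ and $M$ on each phase.

By tameness, rounding errors in the formula are amplified by at most $2^{O(b)}$. The relevant codewords can be identified from approximations with error $\sigma/2$, because they lie within $4\sigma$ and distinct codewords are $10\sigma$ apart. So both the approximation of $f$ and $\nabla f$ and the decoding of a solution take polynomial time. ∎

## 7. Proof of Theorem 2(c)

Let $\Pi$ be the projection onto $[-\frac12,\frac12]^{2d}$, and define $T=(\nabla_xf,-\nabla_yf)\circ\Pi$ on $\mathbb R^{2d}$. Then $|T|\le1$ and $T$ is $1$-Lipschitz. A point $z$ of the cube is a solution exactly when $T_i(z)(z_i-z_i')\le\varepsilon$ for all $i$ and all $z_i'\in[-\frac12,\frac12]$.

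Put $k=\lceil\log_2(8/\varepsilon)\rceil$ and $s=\varepsilon/(8k)$. The algorithm repeatedly samples $\xi\sim\mathcal N(0,I_{2d})$ and tests $\Pi(s\xi)$ with one query. It suffices to show that each sample succeeds with probability at least $\frac14\exp(-256k^2/\varepsilon^4)$.

Let $\bar T(v)=\mathbb E\,T(v+s\xi)$. By Brouwer's theorem, there is a point $v$ with $|v|\le2/\varepsilon$ and

$$v=-(2/\varepsilon)\,\bar T(v).$$

We first show that the shifted sample $z=\Pi(v+s\xi)$ is a solution with probability at least $1/2$.

Let $\Delta_i=T_i(v+s\xi)-\bar T_i(v)$. Each $\Delta_i$ is a centred $s$-Lipschitz function of $\xi$, and $\sum_i\mathbb E\Delta_i^2\le1$. The Gaussian Poincaré inequality, $\operatorname{Var}g(\xi)\le\mathbb E|\nabla g(\xi)|^2$, gives $\mathbb E\Delta_i^2\le s^2$. For $j\ge2$, apply it to $\Delta_i^j$ and then use Cauchy–Schwarz:

$$\mathbb E\Delta_i^{2j}\le(\mathbb E\Delta_i^j)^2+j^2s^2\,\mathbb E\Delta_i^{2j-2}\le(1+j^2)s^2\,\mathbb E\Delta_i^{2j-2}.$$

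Hence $\sum_i\mathbb E\Delta_i^{2k}\le(2ks)^{2k-2}=(\varepsilon/4)^{2k-2}$. By Markov's inequality,

$$\Pr\big[\max_i|\Delta_i|>\varepsilon/2\big]\le16\cdot4^{-k}\varepsilon^{-2}\le\tfrac14.$$

Call $i$ *heavy* if $|\bar T_i(v)|\ge\varepsilon/2$. There are at most $4/\varepsilon^2$ heavy indices. By Chebyshev's inequality, the probability that $|s\xi_i|>1/2$ for some heavy $i$ is at most $16s^2/\varepsilon^2\le1/4$.

Suppose neither bad event occurs.

* If $i$ is not heavy, then $|T_i(z)|\le\varepsilon$.
* If $\bar T_i(v)\ge\varepsilon/2$, then $v_i\le-1$. So $z_i=-\frac12$ and $T_i(z)\ge0$.
* If $\bar T_i(v)\le-\varepsilon/2$, then likewise $z_i=\frac12$ and $T_i(z)\le0$.

The condition for coordinate $i$ holds in each case, so $z$ is a solution.

Finally, the density of $\mathcal N(v,s^2I)$ with respect to $\mathcal N(0,s^2I)$ has second moment $e^{|v|^2/s^2}$. By Cauchy–Schwarz,

$$\tfrac14\le\Pr[\Pi(v+s\xi)\text{ is a solution}]^2\le e^{|v|^2/s^2}\,\Pr[\Pi(s\xi)\text{ is a solution}].$$

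Since $|v|^2/s^2\le256k^2/\varepsilon^4$, the claim follows. ∎

## 8. What remains open

We have not optimized $\alpha$, $\varepsilon_0$ or the dimension $8$. For coordinatewise stationarity of normalized functions in unbounded dimension, Theorem 2 places the logarithm of the randomized query complexity between $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ and $O(\varepsilon^{-4}\log^2(1/\varepsilon))$. The correct power of $1/\varepsilon$ is open.
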